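# The Debye–Hückel term for quantum jellium and sharp correlation estimates at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seiringer proved that the free energy of jellium at high density and fixed fugacity equals the ideal gas term plus the exchange term, up to an error $O(\rho^{4/3-1/144})$. We prove that the next term is the Debye–Hückel term, of order $\rho^{7/6}$, and that the remainder is $O(\rho)$. This holds in the thermodynamic limit, for fermions at every fugacity and for bosons above the critical temperature. We also improve the exponent of the relative entropy in Seiringer's correlation estimate from $1/16$ to the optimal value $1/2$, for general nonnegative pair potentials.

## 1. Introduction and results

Let $\Lambda\subset\mathbb R^3$ be a cube of side $L$. We work in the bosonic ($\varepsilon=1$) or fermionic ($\varepsilon=-1$) Fock space over $L^2(\Lambda;\mathbb C^q)$. For a pair potential $v$ and a background density $\rho$, put
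$$
W_v=\sum_{i<j}v(x_i-x_j)-\rho\sum_i\int_\Lambda v(x_i-y)\,dy+\frac{\rho^2}2\iint_{\Lambda^2}v(x-y)\,dx\,dy .
$$
The jellium Hamiltonian is $H=H_0+\alpha W$, where $H_0=-\sum_i\Delta_i$ has Dirichlet boundary conditions and $W=W_{1/|x|}$. The limit
$$
f=-\lim_{L\to\infty}(\beta L^3)^{-1}\ln\operatorname{Tr}e^{-\beta H}
$$
exists by a theorem of Lieb and Narnhofer [LN].

Let $\gamma(p)=(z^{-1}e^{\beta p^2}-\varepsilon)^{-1}$, with inverse Fourier transform $\tilde\gamma$. The fugacity $z=e^{\beta\mu}$ is fixed by $q\tilde\gamma(0)=\rho$. For bosons we assume $z<1$. Let $f_0$ be the free energy density of the ideal gas, and set
$$
e_{\rm x}=\frac{\varepsilon q}2\int\frac{\tilde\gamma(x)^2}{|x|}\,dx,\qquad
\chi=q\int\gamma(1+\varepsilon\gamma)\frac{dp}{(2\pi)^3},\qquad
\kappa^2=4\pi\alpha\beta\chi .
$$
We write $\Gamma_0$ for the ideal Gibbs state with periodic boundary conditions, $\bar\rho$ for its density, and $\mathcal S(\Gamma,\Gamma')=\operatorname{Tr}\Gamma(\ln\Gamma-\ln\Gamma')$ for relative entropy. Constants $c,C>0$ depend only on $q$ and $z$. They are locally uniform in $z\in(0,\infty)$ for fermions and in $z\in(0,1)$ for bosons.

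### Previous results

Extending the ground state result of Graf and Solovej [GS], Seiringer [S1, Theorems 1 and 2] proved
$$
-C\alpha\rho^{4/3}(\alpha\rho^{-1/3})^{1/48}\le f-f_0-\alpha e_{\rm x}\le0. \tag{1.1}
$$
His main tool [S1, Theorem 3] concerns $U_r=\int n_{r,\xi}(n_{r,\xi}-1)\,d\xi$, where $n_{r,\xi}$ counts the particles in the ball of radius $r$ about $\xi$. With $s=\mathcal S(\Gamma,\Gamma_0)/L^3$ and $2r\le d\le L/2$, it reads
$$
L^{-3}\operatorname{Tr}U_r(\Gamma-\Gamma_0)\ge-Cr^3\bar\rho(1+r^3\bar\rho)\big[d^3(1+\beta d^{-2})s+\beta^{1/2}d^{-1}\big]^{1/4}. \tag{1.2}
$$
The best choice of $d$ gives an error of order $s^{1/16}$. Variants of this argument appear in [S2, DMS]. Square-root entropy bounds for bosonic one-body observables appear in [LNR].

To my knowledge, (1.1) is the best previous bound for this model. A correction $-\kappa^3/(12\pi\beta)$ is predicted by the summation of ring diagrams [MW]. Rigorous Debye–Hückel theory covers classical systems [K, I, BL] and charge-symmetric quantum systems with Boltzmann statistics [F]; see the review [BM]. The results [CHN, BLPS] on the correlation energy of Fermi gases concern zero temperature.

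### New results

**Theorem 1.** If $\alpha\rho^{-1/3}\le c$, then
$$
\Big|f-f_0-\alpha e_{\rm x}+\frac{\kappa^3}{12\pi\beta}\Big|\le C\alpha^2\rho .
$$

The new term has size $\alpha\rho^{4/3}(\alpha\rho^{-1/3})^{1/2}$. So the optimal exponent in (1.1) is $1/2$. The remainder has the order of the next term of formal perturbation theory, whose coefficient we do not determine.

**Theorem 2.** Let $w\ge0$ be a symmetric function on $\Lambda^2$. Put $U=\sum_{i<j}w(x_i,x_j)$ and $\bar w(x)=\int w(x,y)\,dy$, and assume
$$
\mathcal V=\bar\rho^2\iint w^2+\bar\rho^3\int\bar w^2<\infty .
$$
Then, for every $L$, every $\beta$ and every state $\Gamma$,
$$
\operatorname{Tr}U\Gamma\ge\operatorname{Tr}U\Gamma_0-\sqrt{2c_z\,\mathcal V\,\mathcal S(\Gamma,\Gamma_0)},
$$
where $c_z=1+z$ for fermions and $c_z=6/(1-z)$ for bosons. The exponent $1/2$ is optimal.

No positive definiteness is assumed. For $U_r$, the error per volume is at most $Cr^3\bar\rho(1+r^3\bar\rho)^{1/2}(r^3s)^{1/2}$. This implies (1.2) when $r^3s\le1$. When $r^3s>1$, (1.2) already follows from $U_r\ge0$.

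For the full Coulomb energy we obtain the sharp constant as well.

**Corollary 3.** Let $\beta=1$. Along a sequence $L\to\infty$, let $\Gamma_L$ be states with $\operatorname{Tr}H_0\Gamma_L<\infty$, $L^{-3}\operatorname{Tr}N\Gamma_L\to\rho$ and $L^{-3}\mathcal S(\Gamma_L,\Gamma_0)\to s\le c$. Then
$$
\liminf L^{-3}\operatorname{Tr}W\Gamma_L\ge e_{\rm x}-\chi(3\pi s)^{1/3}-Cs^{2/3}.
$$
The coefficient of $s^{1/3}$ is optimal.

### Methods

Theorem 2 adapts the proof of Janson's lower tail inequality [J].

For the lower bound in Theorem 1, we dominate the partition function by that of a charge-symmetric classical gas of clusters. We then apply the complex translation of McBryan and Spencer [MS], in the spirit of [K, F].

For the upper bound, we condition the ideal gas on a noisy measurement of its density. A beam splitter then cancels the estimated density fluctuation. The entropy cost is controlled by a version of Shannon's bound for the Gaussian channel.

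We use without comment the Gibbs variational principle, the Golden–Thompson inequality, and the convexity of relative entropy and its monotonicity under channels [OP]. By scaling, **we take $\beta=1$ from now on**. Theorem 1 then asserts an error $O(\alpha^2)$ as $\alpha\to0$.

## 2. The ideal gas on a torus

Let $\mathbb T$ be a cubic torus of large side $\ell$ and volume $V$, and let $|x|$ denote the distance to $0$. Sums over $k$ and $p$ run over $(2\pi/\ell)\mathbb Z^3$, and $h(x)=V^{-1}\sum_k\hat h(k)e^{ikx}$. Define the one-particle operators
$$
J=ze^{\Delta},\qquad\gamma=J(1-\varepsilon J)^{-1},\qquad B=\sqrt{\gamma(1+\varepsilon\gamma)} .
$$
The kernels $\tilde\gamma,\tilde B$ are periodizations of Schwartz functions, so they are bounded in $L^1\cap L^\infty$ uniformly in $\ell$. Put $P=q\tilde\gamma^2$ and $T=q\tilde B^2$. Let $\Xi=\det(1-\varepsilon J)^{-\varepsilon}$ be the partition function.

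Let $\mathbb E$ denote expectation over the particle positions in $\Gamma_0$. Write $n=\sum_i\delta_{x_i}$, $\nu=n-\bar\rho\,dx$ and $\nu(h)=\int h\,d\nu$. By Wick's rule, $\mathbb E\nu(h)^2=\langle h,Sh\rangle$, where $S$ is the Fourier multiplier
$$
S(k)=\bar\rho+\varepsilon\hat P(k).
$$
Put $\bar\chi=S(0)=\hat T(0)$. We have $\hat P(0)-\hat P(k)=\frac q{2V}\sum_p(\gamma(p+k)-\gamma(p))^2$, and similarly for $T$. Hence
$$
c\le S\le C,\qquad|S(k)-\bar\chi|+|\hat T(k)-\bar\chi|\le C\min(1,k^2). \tag{2.1}
$$
The quantities $\bar\rho$, $\bar\chi$, $S(k)$, $\frac\varepsilon2\int P/|x|$ and $\mu\rho-V^{-1}\ln\Xi$ differ by $O(1/\ell)$ from their limits $\rho$, $\chi$, $S_\infty(k)$, $e_{\rm x}$ and $f_0$.

**Lemma 4.** Let $\psi(x)=x-\ln(1+x)$ and $0\le m(k)\le4\pi\alpha/k^2$. Then
$$
\frac12\int\psi(mS_\infty)\frac{dk}{(2\pi)^3}\le\frac{\kappa^3}{12\pi}+C\alpha^2 .
$$
If $m(k)=4\pi\alpha/k^2$ for $\alpha\le|k|\le1$, the two sides differ by $O(\alpha^2)$.

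*Proof.* Differentiation in $\kappa$ gives $\frac12\int\psi(\kappa^2/k^2)\,dk/(2\pi)^3=\kappa^3/(12\pi)$. Since $0\le\psi'(x)\le x$, replacing $\chi$ by $S_\infty(k)$ costs at most $C\alpha^2\int k^{-4}\min(1,k^2)\,dk$. Since $\psi(x)\le\min(x,x^2)$, the regions $|k|<\alpha$ and $|k|>1$ contribute $O(\alpha^2)$. ∎

### Nearby quasi-free states

For self-adjoint $A$ with $\|A\|\le c$, let $\Gamma_{[A]}$ be the normalized second quantization of $J_A=J^{1/2}(1+A)J^{1/2}$. The identity
$$
1-\varepsilon J_A=(1-\varepsilon J)^{1/2}(1-\varepsilon\gamma^{1/2}A\gamma^{1/2})(1-\varepsilon J)^{1/2}
$$
gives its partition function $\Xi e^{\mathcal L(A)}$ and its one-particle density matrix $\gamma_{[A]}$:
$$
\mathcal L(A)=\sum_{m\ge1}\frac{\varepsilon^{m-1}}m\operatorname{tr}(\gamma A)^m,\qquad
\gamma_{[A]}=\gamma+BA(1-\varepsilon\gamma A)^{-1}B. \tag{2.2}
$$
In particular, $\mathcal L(A)=\operatorname{tr}\gamma A+O(V\|A\|^2)$.

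For a function $h$ we have $\mathbb Ee^{n(h)}=e^{\mathcal L(e^h-1)}$. Estimating the terms $m\ge2$ by Hilbert–Schmidt norms gives $|\ln\mathbb Ee^{\nu(h)}|\le C\|h\|_2^2$ for complex $h$ with $\|h\|_\infty\le c$. By rescaling $h$, and by Cauchy's estimate, all real $h$ satisfy
$$
\mathbb E\exp\frac{c|\nu(h)|}{\|h\|_2+\|h\|_\infty}\le C,\qquad
|\mathbb E\nu(h)^3|\le C\|h\|_\infty\|h\|_2^2. \tag{2.3}
$$

### Clusters

A cluster is a signed measure $\omega=\sum_{i=1}^je_i\delta_{x_i}$ with $e_i=\pm1$. We write $|\omega|=j$. Define a positive measure $\lambda$ on clusters as follows.

* For bosons, all $e_i=1$, and clusters of size $j$ have measure $\frac qjJ(x_1,x_2)\cdots J(x_j,x_1)\,dx_1\cdots dx_j$.
* For fermions, $\delta_x$ has measure $\bar\chi\,dx$, and $\delta_x-\delta_y$ has measure $\frac12P(x-y)\,dx\,dy$.

In both cases, direct summation gives
$$
\int\sum_ih(x_i)\,d\lambda=\bar\rho\int h,\qquad
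\int\sum_{i\ne l}e_ie_l\,h(x_i,x_l)\,d\lambda=\varepsilon\iint P(x-y)h(x,y). \tag{2.4}
$$
Thus $\int\omega(h)^2d\lambda=\langle h,Sh\rangle$. The measure $\lambda$ is translation invariant, and
$$
\int e^{c|\omega|}d\lambda\le CV,\qquad
\int e^{c|\omega|}\sum_{i\ne l}v(x_i-x_l)^2\,d\lambda\le CV[v]^2, \tag{2.5}
$$
where $[v]^2=\int_{|x|\le1}v^2+\sup_{|x|\ge1}v^2$. For bosons, (2.5) holds because the kernel of $J^m$ has $L^1$ and $L^\infty$ norms at most $Cz^m$.

For bosons, expanding the determinant gives
$$
\ln\mathbb E\prod_ih(x_i)=\int\Big(\prod_{x\in\omega}h(x)-1\Big)d\lambda\qquad(z\|h\|_\infty<1). \tag{2.6}
$$
So $n$ is the sum of the clusters of a Poisson process with intensity $\lambda$. This is the usual cycle representation of the ideal Bose gas.

For both statistics, real $\phi$ and $1\le a\le1+c$,
$$
\big|\mathbb E\,a^Ne^{in(\phi)}\big|\le\exp\int\big(a^{|\omega|}\cos\omega(\phi)-1\big)\,d\lambda. \tag{2.7}
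$$
For bosons this follows from (2.6). For fermions, the left side is $|\det(1+A)|$ with $A=\gamma^{1/2}(h-1)\gamma^{1/2}$ and $h=ae^{i\phi}$. Using $\ln(1+x)\le x$,
$$
\begin{aligned}
\ln|\det(1+A)|&\le\tfrac12\operatorname{tr}(A+A^*+A^*A)\\
&=\bar\chi\int\operatorname{Re}(h-1)+\tfrac12\iint P(x-y)\operatorname{Re}\big(h(x)\overline{h(y)}-1\big),
\end{aligned}
$$
which is (2.7).

## 3. Proof of Theorem 2

Take $\mathbb T=\Lambda$. We use only exact identities from Section 2, so $L$ is arbitrary. For $t\ge0$, let $\mathbb E_t$ be the expectation with weight proportional to $e^{-tU}$. We claim that
$$
\mathbb E_tU\ge\mathbb EU-tc_z\mathcal V. \tag{3.1}
$$
Integrating (3.1) gives $\ln\mathbb Ee^{-tU}\le-t\mathbb EU+t^2c_z\mathcal V/2$. Measuring positions decreases relative entropy, so
$$
-t\operatorname{Tr}U\Gamma\le\mathcal S(\Gamma,\Gamma_0)+\ln\mathbb Ee^{-tU}.
$$
Optimizing over $t$ proves the inequality of the theorem.

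To prove (3.1), note that every finite configuration $\zeta$ satisfies
$$
\frac{\mathbb Ee^{-tU(n+\zeta)}}{\mathbb Ee^{-tU(n)}}\ge1-tU(\zeta)-t\,\mathbb E_t\iint w\,d\zeta\,dn. \tag{3.2}
$$

**Fermions.** Include the spin in the position variable. The process is then determinantal with kernel $\gamma$, and a configuration has weight $\Xi^{-1}\det[J(x_i,x_j)]$. By Fischer's determinant inequality, adding a point $x$ multiplies this weight by at most $J(x,x)$. Adding a point cannot decrease $U$. Since $J\le(1+z)\gamma$, the spatial density under $\mathbb E_t$ is at most $(1+z)\bar\rho$.

We use two known facts.

* The reduced Palm measure $\mathbb E^{xy}$ at two points is determinantal. Its kernel is the corresponding Schur complement of $\gamma$, hence at most $\gamma$ as an operator [ST].
* If $0\le\gamma_1\le\gamma_2<1$ are trace class, the determinantal process of $\gamma_1$ is stochastically dominated by that of $\gamma_2$ ([G]; see also [L]).

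Let $\rho_2\le\bar\rho^2$ be the pair density. Since $e^{-tU}$ is a decreasing function of the configuration,
$$
\mathbb E\,Ue^{-tU}=\tfrac12\iint w\rho_2\,\mathbb E^{xy}e^{-tU(n+\delta_x+\delta_y)}\ge\tfrac12\iint w\rho_2\,\mathbb Ee^{-tU(n+\delta_x+\delta_y)}.
$$
Now (3.2) and the density bound give (3.1).

**Bosons.** Apply the Mecke formula to the Poisson process of clusters. For $h\ge0$ it gives
$$
\mathbb E\,n(h)e^{-tU}=\int\omega(h)\,\mathbb Ee^{-tU(n+\omega)}\,d\lambda .
$$
So the density under $\mathbb E_t$ is at most $\bar\rho$.

A pair of points lies in one cluster or in two. The Mecke formula therefore also gives a positive measure $m$ on configurations such that $\mathbb E[U\Phi]=\int\mathbb E\Phi(n+\zeta)\,m(d\zeta)$ for all $\Phi\ge0$. The choices $\Phi=1$ and $\Phi=U$ show that $m$ has mass $\mathbb EU$ and that
$$
\int\big(U(\zeta)+\bar\rho\,\zeta(\bar w)\big)\,dm=\operatorname{Var}U .
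$$
The choice $\Phi=e^{-tU}$ and (3.2) now give $\mathbb E_tU\ge\mathbb EU-t\operatorname{Var}U$.

In terms of the correlation functions, which satisfy $\rho_j\le j!\,\bar\rho^j$,
$$
\operatorname{Var}U=\tfrac12\int w_{12}^2\rho_2+\int w_{12}w_{13}\rho_3+\tfrac14\int w_{12}w_{34}(\rho_4-\rho_2\otimes\rho_2).
$$
By Wick's rule, the last bracket is a sum over the 20 permutations that do not preserve $\{1,2\}$. Each term has at least two factors $\tilde\gamma$ joining $\{1,2\}$ to $\{3,4\}$. It is thus at most $\bar\rho^2$ times the average of the two corresponding values of $P$. Since $\int P\le\bar\rho z/(1-z)$, Young's inequality gives
$$
\operatorname{Var}U\le\Big(6+\frac{5z}{1-z}\Big)\mathcal V\le c_z\mathcal V .
$$

**Optimality.** Let $\Gamma$ be the ideal Gibbs state at chemical potential $\mu-\delta$. Its relative entropy is $O(\delta^2L^3)$. We have $\partial_\mu(\bar\rho^2+\varepsilon q\tilde\gamma(x)^2)>0$ for $x\ne0$, because $\tilde\gamma$ and $\partial_\mu\tilde\gamma$ have positive Fourier coefficients. So $\operatorname{Tr}U\Gamma$ decreases at first order in $\delta$ whenever $w\ne0$. For $U_r$ the decrease is of order $\delta L^3$. ∎

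## 4. The lower bound in Theorem 1

Let $W_v^{\mathbb T}$ be defined like $W_v$, with $\mathbb T$ in place of $\Lambda$.

**Proposition 5.** Let $v$ be real, even and continuous on $\mathbb T$, with $\hat v\ge0$ and $0<v_0:=v(0)\le c$. Then
$$
\ln\mathbb Ee^{-W_v^{\mathbb T}}\le-\frac{\varepsilon V}2\int Pv+\frac{1+Cv_0}2\sum_k\psi(\hat vS)+CV\big([v]^2+v_0^4\big).
$$

*Proof.* The Fourier series of $v$ converges uniformly. By Fatou's lemma we may therefore assume that $v$ is a trigonometric polynomial. Let $\phi$ be the real centered Gaussian field with covariance $v$. Its law $\mu_v$ lives on a finite-dimensional space, on which the convolution operator $v$ is invertible.

With $a=e^{v_0/2}$ we have $e^{-W_v^{\mathbb T}}=a^N\int e^{in(\phi)-i\rho\int\phi}d\mu_v$. By (2.7), $\mathbb Ee^{-W_v^{\mathbb T}}\le\mathcal Z_1$, where
$$
\mathcal Z_t=\int\exp\Big(t\int\big(a^{|\omega|}\cos\omega(\phi)-1\big)\,d\lambda\Big)d\mu_v(\phi).
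$$
Let $\langle\cdot\rangle_t$ be the associated probability measure. Then $\mathcal Z_0=1$ and
$$
\partial_t\ln\mathcal Z_t=\int\big(a^{|\omega|}\langle\cos\omega(\phi)\rangle_t-1\big)\,d\lambda. \tag{4.1}
$$

Suppose $b$ is real and $\|b\|_\infty\le\sqrt{v_0}$. With $j=|\omega|$, we have
$$
\cosh y-1\le\tfrac12y^2\cosh y,\qquad
a^j\cosh(j\sqrt{v_0})-1\le Cv_0j^2e^{2j\sqrt{v_0}},\qquad
\omega(b)^2\le j\sum_ib(x_i)^2 .
$$
These bounds, (2.5) and translation invariance yield
$$
\int a^{|\omega|}(\cosh\omega(b)-1)\,d\lambda\le\tfrac12\langle b,S'b\rangle,\qquad S':=S+Cv_0. \tag{4.2}
$$

For such $b$ in the range of $v$, shift the contour by $\phi\to\phi+ib$ and take absolute values. The shift is allowed because, by (2.5), the interaction is bounded and analytic in the relevant strip. Since $\operatorname{Re}\cos(x+iy)-\cos x\le\cosh y-1$, we obtain
$$
|\langle e^{i\omega(\phi)}\rangle_t|\le\exp\Big(-\omega(b)+\tfrac12\langle b,(v^{-1}+tS')b\rangle\Big).
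$$
Let $\hat K_t=\hat v/(1+t\hat vS')$ and $R_t=v-K_t$. Both kernels are positive definite and bounded by $v_0$. If $|\omega|\le v_0^{-1/2}$, the choice $b=K_t*\omega$ is admissible. It gives
$$
a^{|\omega|}\langle\cos\omega(\phi)\rangle_t\le e^{\Theta(\omega)},\qquad
\Theta(\omega):=-\sum_{i<l}e_ie_l\,v(x_i-x_l)+\tfrac12\langle\omega,R_t*\omega\rangle .
$$
For all clusters, $|\Theta|\le|\omega|^2v_0$. So $e^\Theta-1\le\Theta+\Theta^2$ when $|\omega|\le v_0^{-1/2}$. By (2.5), the integral of $a^{|\omega|}+|\Theta|$ over the larger clusters is at most $CVv_0^4$. Hence (4.1) is at most $\int(\Theta+\Theta^2)\,d\lambda+CVv_0^4$.

By (2.4) and (2.5),
$$
\int\Theta\,d\lambda=-\frac{\varepsilon V}2\int Pv+\frac12\sum_kS\hat R_t,\qquad
\int\Theta^2d\lambda\le CV\big([v]^2+v_0R_t(0)\big).
$$
Moreover, $VR_t(0)=\sum_k\hat R_t\le C\sum_kS'\hat R_t$, and $\int_0^1S'\hat R_t\,dt=\psi(\hat vS')$. Finally, $\psi(x)/x^2$ is decreasing, so $\psi(\hat vS')\le(1+Cv_0)\psi(\hat vS)$. Integrating (4.1) over $t\in[0,1]$ proves the proposition. ∎

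We apply this to the Coulomb potential. Let $B_r$ be the ball of radius $r$ about $0$. The Fefferman–de la Llave formula [FL] is
$$
\frac\alpha{|x|}=\frac\alpha\pi\int_0^\infty(1_{B_r}*1_{B_r})(x)\,\frac{dr}{r^5}.
$$
Write this as $v_<+v+v_>$ by splitting the integral at $r=\alpha^{1/2}$ and $r=\alpha^{-1}$. Each piece is nonnegative and positive definite, and
$$
\int v_<\le C\alpha^2,\qquad v(0)\le C\alpha^{1/2},\qquad[v]^2\le C\alpha^2,\qquad v_>(0)=\tfrac43\alpha^2 .
$$
Dropping positive terms gives $W_{v_<}\ge-C\alpha^2N$. For large $L$,
$$
\begin{aligned}
W_{v_>}&=\frac\alpha{2\pi}\int_{1/\alpha}^\infty\frac{dr}{r^5}\int\big(n_{r,\xi}-\rho|(\xi+B_r)\cap\Lambda|\big)^2d\xi-\tfrac23\alpha^2N\\
&\ge\frac{c\alpha}L(N-\rho L^3)^2-\tfrac23\alpha^2N .
\end{aligned}
$$
Here we kept only the balls that have $r\ge2L$ and contain $\Lambda$.

Embed $\Lambda$ in the torus of side $L+4/\alpha$ and periodize $v$, which has range $2/\alpha$. For configurations in $\Lambda$, the pair interaction is unchanged, and $W_v\ge W_v^{\mathbb T}-C_\alpha L^2$. Completing the square in $N-\rho L^3$ gives
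$$
H\ge H_0-\mu N+W_v^{\mathbb T}+(\mu-C\alpha^2)\rho L^3-C_\alpha L^2 .
$$
The Dirichlet form domain embeds in the periodic one. The min-max principle and Golden–Thompson therefore give
$$
-\ln\operatorname{Tr}e^{-H}\ge(\mu-C\alpha^2)\rho L^3-\ln\Xi-\ln\mathbb Ee^{-W_v^{\mathbb T}}-C_\alpha L^2 .
$$
Apply Proposition 5, divide by $L^3$ and let $L\to\infty$. We have $\int P(v_<+v_>)\le C\alpha^2$ and $\hat v\le4\pi\alpha/k^2$. Lemma 4 then yields
$$
f\ge f_0+\alpha e_{\rm x}-\frac{\kappa^3}{12\pi}-C\alpha^2. \tag{4.3}
$$

## 5. A trial state on the torus

Let $j_*$ be the least integer with $2^{-j_*}\le\alpha$, and take $\ell=2^{4j_*}\asymp\alpha^{-4}$. We write $a\approx b$ if $a-b=O(\alpha^m)$ for every $m$. For operators this refers to the trace norm $\|\cdot\|_1$.

Fix a real radial $\theta\in C_c^\infty(\{\frac12<|k|<2\})$ with $\sum_{j\in\mathbb Z}\theta(2^jk)^2=1$ for $k\ne0$. Put
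$$
M_j(k)=\frac{4\pi\alpha}{k^2}\theta(2^jk)^2,\qquad M=\sum_{j=0}^{j_*}M_j,\qquad\hat K=\frac M{1+MS}.
$$
Then $M=4\pi\alpha/k^2$ for $\alpha\le|k|\le1$, and $M$ is supported in $\alpha/4\le|k|\le2$. Also $\hat K\le C\alpha/(k^2+\alpha)$. Comparing sums with integrals gives
$$
\|K\|_\infty\le\frac1V\sum_kM\le C\alpha,\qquad
\|K\|_2^2\le\frac1V\sum_kM\hat K\le C\alpha^{3/2},\qquad
\frac1V\sum_kk^2M^2\le C\alpha^2. \tag{5.1}
$$

**Proposition 6.** Let $w$ be an even function on $\mathbb T$ with $0\le w\le C/|x|$ and $\alpha\hat w\ge(1-C\alpha)M$. There is a state $\Gamma'$ commuting with $N$, with $\operatorname{Tr}N\Gamma'\approx\bar\rho V$, whose pair density $\rho_2'$ satisfies
$$
\mathcal S(\Gamma',\Gamma_0)+\frac\alpha2\iint w(x-x')\big(\rho_2'(x,x')-\bar\rho^2\big)
\le\frac{\varepsilon\alpha V}2\int wP-\frac12\sum_k\psi(MS)+C\alpha^2V .
$$

The proof occupies the rest of this section.

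### Step 1. A noisy measurement of the density

Let $\varphi$ be the Schwartz function with $\hat\varphi=\sqrt{4\pi}\,\theta/|k|$. For $i=(j,a)$ with $0\le j\le j_*$ and $a\in2^j\mathbb Z^3/\ell\mathbb Z^3$, let $f_i$ be the periodization of
$$
\alpha^{1/2}2^{-j/2}\varphi\big(2^{-j}(x-a)\big).
$$
Two momenta in the support of $M_j$ differ by less than $2\pi2^{-j}$. Summation over $a$ therefore gives the first of the relations
$$
\sum_a|f_{j,a}\rangle\langle f_{j,a}|=M_j,\qquad
\sum_a|f_{j,a}(x)|\le C\alpha^{1/2}2^{-j/2},\qquad
\|f_{j,a}\|_2\le C\alpha^{1/2}2^j. \tag{5.2}
$$
The other two follow from the decay of $\varphi$.

Define $(Fh)_i=\langle f_i,h\rangle$, so that $F^*F=M$. The random vector $X=F\nu$ has covariance $\Sigma=FSF^*$.

Call $i=(j,a)$ *fine* if $2^j\le\alpha^{-1/4}$, and *coarse* otherwise. Given $n$, draw independent variables $Y_i$ as follows.

* For coarse $i$, $Y_i$ is Gaussian with mean $X_i$ and variance 1. Let $\pi_i$ be the standard Gaussian law.
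* For fine $i$, let $\pi_i$ be the four-point Gauss quadrature rule for the standard Gaussian law. It is a probability measure with the Gaussian moments up to order 7. The density of $Y_i$ with respect to $\pi_i$ is
$$
p_x(y)=1+xy+\tfrac12x^2(y^2-1)+\tfrac16x^3(y^3-3y),\qquad x=X_i1_{\{|X_i|\le x_0\}}.
$$
The constant $x_0>0$ is chosen so that $p_x\ge\frac12$ at the four nodes whenever $|x|\le x_0$.

We use bounded noise at fine scales to avoid a logarithm in the final error.

Let $\mathcal G_0$ be the event that $|X_i|\le x_0$ for all fine $i$. By (2.3) and (5.2), it has probability $\approx1$. The noise has three further properties.

**(a)** On $\mathcal G_0$, the conditional moments of $Y$ up to order three equal those of $X$ plus a standard Gaussian vector. This follows from the orthogonality of the Hermite polynomials in $p_x$.

**(b)** $\int e^{by}d\pi_i\le e^{b^2/2}$ for real $b$. Indeed, the quadrature rule underestimates the integral of any function with nonnegative eighth derivative.

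**(c)** $\int p_x\ln p_x\,d\pi_i=x^2/2+O(|x|^5)$. Indeed, up to $O(|x|^5)$, the second, third and fourth moments of $\delta=p_x-1$ are $x^2+x^4/2$, $3x^4$ and $3x^4$. Insert these in $(1+\delta)\ln(1+\delta)=\delta+\delta^2/2-\delta^3/6+\delta^4/12+O(|\delta|^5)$.

Let $\mathbf E$ denote expectation over $(n,Y)$. Let $p(y|n)$ be the conditional density of $Y$ with respect to $\pi=\bigotimes_i\pi_i$. Put $p(y)=\mathbb Ep(y|n)$ and $\Phi_y(n)=p(y|n)/p(y)$. We claim that the mutual information $I=\mathbf E\ln\Phi_Y(n)$ satisfies
$$
I\le\tfrac12\sum_k\ln(1+MS)+C\alpha^2V\le C\alpha V. \tag{5.3}
$$

First, (c), (2.3) and (5.2) give
$$
\mathbf E\ln p(Y|n)\le\tfrac12\operatorname{tr}\Sigma+CV\sum_{1\le2^j\le\alpha^{-1/4}}2^{-3j}(\alpha^{1/2}2^j)^5\le\tfrac12\operatorname{tr}\Sigma+C\alpha^2V .
$$
Next, put $A=\Sigma(1+\Sigma)^{-1}$. The variational principle gives
$$
\mathbf E\ln p(Y)\ge\tfrac12\mathbf E\langle Y,AY\rangle-\ln\int e^{\langle y,Ay\rangle/2}d\pi .
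$$
By (a), $\mathbf E\langle Y,AY\rangle\approx\operatorname{tr}\Sigma$. Write $e^{\langle y,Ay\rangle/2}$ as the average of $e^{\langle y,A^{1/2}\zeta\rangle}$ over a standard Gaussian vector $\zeta$. Then (b) bounds the last integral by $\det(1-A)^{-1/2}=\det(1+\Sigma)^{1/2}$. Since $\det(1+\Sigma)=\prod_k(1+MS)$, this proves (5.3).

### Step 2. The estimated field is small

Define the real trigonometric polynomial
$$
u=F^*(1+\Sigma)^{-1}Y=(1+MS)^{-1}F^*Y .
$$
We claim that, for a suitable constant $C_0$, the event $\mathcal G=\{\|u\|_\infty\le C_0\alpha^{1/2}\}$ has probability $\approx1$.

Put $\xi=Y-X$ and write
$$
u=\sum_{i\text{ fine}}\xi_if_i+u',\qquad u'=K*\nu+\sum_i\xi_ih_i .
$$
Here $h_i=(1+MS)^{-1}f_i$ for coarse $i$, and $h_i=-MS(1+MS)^{-1}f_i$ for fine $i$.

On $\mathcal G_0$ the fine $\xi_i$ are bounded. So $\sum_{i\text{ fine}}|\xi_if_i|\le C\alpha^{1/2}$ by (5.2).

Coarse momenta satisfy $|k|\le2\alpha^{1/4}$, and $MS\le C\alpha^{1/2}$ at fine momenta. Hence (5.2) gives $\sum_ih_i(x)^2\le C\alpha^{5/4}$. Given $n\in\mathcal G_0$, the $\xi_i$ are independent, centered and uniformly sub-Gaussian. Together with (2.3) and (5.1), this gives
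$$
\mathbf E\,1_{\mathcal G_0}|u'(x)|^m\le C_m\alpha^{5m/8}\qquad\text{for all }m\ge1 .
$$
Since $u'$ has momenta $|k|\le2$, Bernstein's inequality gives $\|u'\|_\infty\le C\|u'\|_{L^m(\mathbb T)}$. The event $\mathcal G_0\cap\{\|u'\|_\infty>\alpha^{1/2}\}$ thus has probability at most $C_mV\alpha^{m/8}$. This proves the claim.

### Step 3. The conditioned state

For a function $\Phi$ of the positions, put $\mathcal R(\Phi)=\Gamma_0^{1/2}\Phi\,\Gamma_0^{1/2}$. This is the Petz recovery map of the position measurement [OP]. It is a channel from probability densities to quantum states, so
$$
\mathcal S(\mathcal R(\Phi),\mathcal R(\Psi))\le\mathbb E\,\Phi\ln(\Phi/\Psi). \tag{5.4}
$$
Moreover, $\mathcal R(e^{\nu(h)})=(\mathbb Ee^{\nu(h)})\,\Gamma_{[e^h-1]}$ for small real $h$.

Let $\mathfrak g(\Phi)$ be the one-particle density matrix of $\mathcal R(\Phi)$. It is linear in $\Phi$, and $\|\mathfrak g(\Phi)\|_1\le\mathbb EN|\Phi|$. Expanding (2.2) in $h$ and polarizing gives
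$$
\begin{aligned}
\mathfrak g(\nu(h))&=BhB,\\
\mathfrak g(\nu(h)\nu(h'))&=\langle h,Sh'\rangle\gamma+B(hh'+\varepsilon h\gamma h'+\varepsilon h'\gamma h)B .
\end{aligned}\tag{5.5}
$$
Define
$$
\Gamma_Y=\mathcal R(\Phi_Y),\qquad G=\mathfrak g(\Phi_Y)-\gamma,\qquad D=BuB .
$$
Then $\mathbf E\Gamma_Y=\Gamma_0$ and $\mathbf EG=0$. For a polynomial $Q$,
$$
\mathbf E[Q(Y)G]=\mathfrak g\big(\mathbf E[Q(Y)\mid n]\big)-\mathbf E[Q(Y)]\,\gamma. \tag{5.6}
$$

The volume, the number of indices, and every fixed moment of $N$ and $Y_i$ are bounded by powers of $1/\alpha$. Also $\|G\|_1\le\mathbf E[N\mid Y]+\bar\rho V$. By Hölder's inequality, inserting or removing $1_{\mathcal G}$ or $1_{\mathcal G_0}$ therefore changes each polynomial expectation below by a quantity $\approx0$.

By (a) and (5.6), expectations of degree at most three in $Y$ can thus be computed, up to $\approx0$, as if $\xi$ were an independent standard Gaussian vector. With $K_x=K(\cdot-x)$, this gives
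$$
\begin{gathered}
\mathbf Eu(x)\approx0,\qquad\mathbf E\,u(x)u(x')\approx K(x-x'),\qquad\mathbf E\,\nu(u)\approx\sum_kS\hat K,\\
\mathbf E[u(x)G]\approx BK_xB\approx\mathbf E[u(x)D].
\end{gathered}\tag{5.7}
$$
Likewise $\mathbf E\,u(x)u(x')u(x'')\approx\mathbb E\,\nu(K_x)\nu(K_{x'})\nu(K_{x''})$. By (2.3), polarization and (5.1),
$$
|\mathbf E\,u(x)u(x')u(x'')|\le C\alpha^{5/2}. \tag{5.8}
$$
Finally, use (5.5) with $h=K_x$ and $h'=K_{x'}$ for $G$, and (5.8) for $D$. This gives
$$
\mathbf E[u(x)u(x')(G-D)]\approx BO_{x,x'}B,\qquad\|O_{x,x'}\|\le C\alpha^2. \tag{5.9}
$$

We need two entropy bounds. For $\|h\|_\infty\le c$, expanding (2.2) gives
$$
\ln\mathbb Ee^{\nu(h)}=\tfrac12\langle h,Sh\rangle+\tfrac16\operatorname{tr}\gamma h^3+\tfrac\varepsilon2\operatorname{tr}\gamma h\gamma h^2+\tfrac13\operatorname{tr}(\gamma h)^3+O(V\|h\|_\infty^4).
$$
The cubic terms integrate $h^{\otimes3}$ against a measure of total variation at most $CV$. On $\mathcal G$, apply (5.4) with $\Phi=\Phi_Y$ and $\Psi$ proportional to $e^{\nu(u)}$. Then (5.7) and (5.8) give
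$$
\mathbf E\,1_{\mathcal G}\,\mathcal S(\Gamma_Y,\Gamma_{[e^u-1]})\le I-\tfrac12\sum_kS\hat K+C\alpha^2V. \tag{5.10}
$$

Second, let $A$ be self-adjoint with $\|A\|\le\alpha^{1/2}$. The variational principle and Golden–Thompson give
$$
\operatorname{tr}(\gamma+G)A\le\mathcal S(\Gamma_Y,\Gamma_0)+\mathcal L(e^A-1)\le\mathcal S(\Gamma_Y,\Gamma_0)+\operatorname{tr}\gamma A+C\alpha V .
$$
Take $A=\alpha^{1/2}\operatorname{sgn}G$. By (5.4), $\mathbf E\,\mathcal S(\Gamma_Y,\Gamma_0)\le I$. Hence
$$
\mathbf E\|G\|_1\le C\alpha^{1/2}V. \tag{5.11}
$$

### Step 4. Feedback

Put $\eta=2C_0(1+\|\gamma\|)\alpha^{1/2}$ and $t=1-\eta$. On $\mathcal G$ define
$$
\gamma_E=\gamma-\frac t\eta D .
$$
Since $\pm D\le\|u\|_\infty\gamma(1+\varepsilon\gamma)$, we have $\gamma_E\ge0$, and also $\gamma_E\le1$ for fermions. So $\gamma_E$ is the one-particle density matrix of a gauge-invariant quasi-free state on a second copy of Fock space.

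Let $a$ and $b$ be the annihilation operators of the two copies. Let $\mathcal C_Y$ be the channel that tensors a state with this quasi-free state and then restricts to the modes $\sqrt t\,a+\sqrt\eta\,b$. It preserves quasi-free states, and it sends a one-particle density matrix $\gamma_1$ to $t\gamma_1+\eta\gamma_E$.

Our trial state is
$$
\Gamma'=\mathbf E\big[1_{\mathcal G}\,\mathcal C_Y\Gamma_Y+1_{\mathcal G^c}\,\Gamma_0\big].
$$
It commutes with $N$. The one-particle density matrix of $\mathcal C_Y\Gamma_Y$ is $\gamma+t(G-D)$, so $\operatorname{Tr}N\Gamma'\approx\bar\rho V$.

### Step 5. The entropy of the trial state

Work on $\mathcal G$. By (2.2), the quasi-free state $\mathcal C_Y\Gamma_{[e^u-1]}$ has one-particle density matrix $\gamma+BAB$, where
$$
A=t\big[(e^u-1)\big(1-\varepsilon\gamma(e^u-1)\big)^{-1}-u\big].
$$
It therefore equals $\Gamma_{[Z]}$ with $Z=A(1+\varepsilon\gamma A)^{-1}$. Expanding in $u$,
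$$
Z=tZ_2+Z_3,\qquad Z_2=\tfrac12u^2+\varepsilon u\gamma u,\qquad\|Z\|\le C\alpha,\qquad\|Z_3\|\le C\alpha^{3/2}.
$$

The operator $\ln J_Z-\ln J$ is bounded, by operator monotonicity of the logarithm. Operator concavity gives
$$
\ln J_Z-\ln J\le\mathcal A(Z):=\int_0^\infty\frac{J^{1/2}}{J+r}\,Z\,\frac{J^{1/2}}{J+r}\,dr .
$$
The map $\mathcal A$ is positive and unital, hence a contraction in operator norm. It is symmetric for the trace pairing and commutes with left and right multiplication by $B$. It also satisfies $\operatorname{tr}\gamma\mathcal A(Z)=\operatorname{tr}\gamma Z$. By monotonicity under $\mathcal C_Y$,
$$
\begin{aligned}
\mathcal S(\mathcal C_Y\Gamma_Y,\Gamma_0)
&=\mathcal S(\mathcal C_Y\Gamma_Y,\Gamma_{[Z]})+\operatorname{tr}\big(\gamma+t(G-D)\big)(\ln J_Z-\ln J)-\mathcal L(Z)\\
&\le\mathcal S(\Gamma_Y,\Gamma_{[e^u-1]})+t\operatorname{tr}(G-D)\mathcal A(Z)+C\alpha^2V .
\end{aligned}
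$$

We bound the expectation of the middle term. On $\mathcal G$ we have $\|D\|_1\le C\alpha^{1/2}V$. With (5.11), the contribution of $Z_3$ is therefore $O(\alpha^2V)$.

The operator $Z_2$ has kernel $u(x)u(x')(\frac12\delta+\varepsilon\tilde\gamma)(x-x')$. By Step 3 and (5.9),
$$
\mathbf E\,1_{\mathcal G}\operatorname{tr}(G-D)\mathcal A(Z_2)\approx q\iint\big(\tfrac12\delta+\varepsilon\tilde\gamma\big)(x-x')\,\big(B\mathcal A(O_{x,x'})B\big)(x',x)\,dx\,dx' .
$$
Here we pass to Gaussian noise before taking kernels, by expanding $Z_2$ as a quadratic polynomial in $Y$ with bounded operator coefficients. The last kernel is continuous and bounded by $\|\tilde B\|_2^2\|O_{x,x'}\|\le C\alpha^2$. So this contribution is $O(\alpha^2V)$ as well.

Convexity of relative entropy, (5.10) and (5.3) now give
$$
\mathcal S(\Gamma',\Gamma_0)\le\tfrac12\sum_k\big[\ln(1+MS)-S\hat K\big]+C\alpha^2V. \tag{5.12}
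$$

### Step 6. The interaction energy

The operators $\gamma$, $G$ and $D$ act trivially on spin. For such operators define the symmetric bilinear form
$$
\mathcal Q(A,A')=\iint w(x-x')\big[q^2A(x,x)A'(x',x')+\varepsilon qA(x,x')A'(x',x)\big]\,dx\,dx' .
$$
It satisfies $|\mathcal Q(A,A')|\le C\ell^2\|A\|_1\sup|A'(x,x')|$. This bound lets us insert or remove $1_{\mathcal G}$ as in Step 3.

Put $\mathcal U=\sum_{i\ne j}w(x_i-x_j)\ge0$. Expanding the fields $\sqrt t\,a+\sqrt\eta\,b$ and using gauge invariance gives
$$
\operatorname{Tr}\mathcal U\,\mathcal C_Y\Gamma_Y=t^2\operatorname{Tr}\mathcal U\Gamma_Y+2t\,\mathcal Q(\gamma+G,\eta\gamma-tD)+\mathcal Q(\eta\gamma-tD,\eta\gamma-tD).
$$
By positivity, $\mathbf E\,1_{\mathcal G}\operatorname{Tr}\mathcal U\Gamma_Y\le\operatorname{Tr}\mathcal U\Gamma_0=\mathcal Q(\gamma,\gamma)$. Since $D$ is linear in $u$, (5.7) gives $\mathbf ED\approx0$ and $\mathbf E\mathcal Q(G,D)\approx\mathbf E\mathcal Q(D,D)$. Therefore
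$$
\iint w\rho_2'\le\iint w\,(\bar\rho^2+\varepsilon P)-t^2\,\mathbf E\mathcal Q(D,D)+C\alpha^2V .
$$

We have $|D(x,x')|\le\|u\|_\infty(|\tilde B|*|\tilde B|)(x-x')$. So the exchange part of $\mathbf E\mathcal Q(D,D)$ is $O(\alpha V)$.

Since $qD(x,x)=(T*u)(x)$, the direct part is $\approx\sum_k\hat w\hat T^2\hat K$. The hypothesis on $\hat w$, together with (2.1) and (5.1), gives
$$
\alpha t^2\sum_k\hat w\hat T^2\hat K\ge(1-C\alpha^{1/2})\sum_kM\hat T^2\hat K\ge\sum_kMS^2\hat K-C\alpha^2V .
$$
Hence
$$
\frac\alpha2\iint w\,(\rho_2'-\bar\rho^2)\le\frac{\varepsilon\alpha V}2\int wP-\frac12\sum_kMS^2\hat K+C\alpha^2V .
$$
Add (5.12) and use $S\hat K+MS^2\hat K=MS$. This proves Proposition 6. ∎

## 6. The upper bound in Theorem 1

We cut the torus state off to a cube and tile $\Lambda$ with copies of it. To leave room for exact neutrality, we use Section 5 at chemical potential $\mu+\alpha^2$. This changes $e_{\rm x}$, $\kappa^3$ and $V^{-1}\ln\Xi$ by $O(\alpha^2)$, and it gives $c\alpha^2\le\bar\rho-\rho\le C\alpha^2$.

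**The effective potential.** Identify $\mathbb T$ with $Q=[0,\ell]^3$. Choose a Lipschitz function $0\le g_0\le1$ on $\mathbb R^3$ supported in $Q$, with $|\nabla g_0|\le C\ell^{1/2}$, that equals 1 at the points of $Q$ at distance at least $\ell^{-1/2}$ from $\partial Q$. Put
$$
\tau(x)=\frac1V\int g_0(y)^2g_0(x+y)^2\,dy,\qquad
w(x)=\sum_{a\in\ell\mathbb Z^3}\frac{\tau(x+a)}{|x+a|}.
$$
Then $\tau(0)=1-O(\ell^{-3/2})$. Also $0\le\tau(0)-\tau(x)\le C|x|/\ell$, because $\|\nabla g_0^2\|_{L^1}\le C\ell^2$. Consequently, on $\mathbb T$,
$$
\big|w(x)-|x|^{-1}\big|\le C\ell^{-1}(1+|x|^{-1}).
$$
In particular $0\le w\le C/|x|$ and $\frac\varepsilon2\int wP=e_{\rm x}+O(\alpha^2)$.

The function $\tau$ is positive definite, so $\tau(x)=\int e^{ipx}m(dp)$ with $m\ge0$. Thus $\hat w(k)=4\pi\int|k-p|^{-2}m(dp)\ge0$. Averaging $\tau(0)-\tau(x)$ against a Gaussian of width $\alpha^{-2}$ gives
$$
m(\{|p|>\alpha^2\})\le C\alpha^{-2}/\ell\le C\alpha^2 .
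$$
So $\hat w(k)\ge(1-C\alpha)4\pi/k^2$ for $|k|\ge\alpha/4$, and Proposition 6 applies to $w$.

Average the resulting state over torus translations, and call it $\Gamma'$ again. By convexity, the inequality of Proposition 6 still holds. The density is now a constant $\rho'\approx\bar\rho$.

The function $\psi(MS_\infty)$ is supported in $|k|\le2$ and has Lipschitz constant at most $C\alpha^{-2}$. Its Riemann sum thus differs from its integral by $O(\alpha^{-2}/\ell)=O(\alpha^2)$. By Lemma 4,
$$
\mathcal S(\Gamma',\Gamma_0)+\frac\alpha2\iint w\,(\rho_2'-\rho'^2)\le V\Big(\alpha e_{\rm x}-\frac{\kappa^3}{12\pi}+C\alpha^2\Big). \tag{6.1}
$$

**Localization.** Put $g=\vartheta g_0$, where $\vartheta>0$ is determined by $\rho'\int g^2=\rho V$. Then $1-C\alpha^2\le\vartheta\le1$.

Let $\Gamma^g$ be obtained from $\Gamma'$ by the channel of Step 4, with the vacuum in the second copy and with the modes $g\,a+\sqrt{1-g^2}\,b$. This channel multiplies each $j$-particle density matrix by $g^{\otimes j}$ on both sides, and it preserves quasi-free states.

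Write $\mathcal F(\Gamma)=\operatorname{Tr}H_0\Gamma+\operatorname{Tr}\Gamma\ln\Gamma$, with the periodic kinetic energy for states on $\mathbb T$. If $\Gamma^{\rm qf}$ is the quasi-free state with the same one-particle density matrix as $\Gamma$, then
$$
\mathcal F(\Gamma)=\mathcal F(\Gamma^{\rm qf})+\mathcal S(\Gamma,\Gamma^{\rm qf}).
$$
The last term is the nonfreeness of Gottlieb and Mauser [GM]. By monotonicity, it does not increase when we pass from $\Gamma'$ to $\Gamma^g$.

We treat the first term as in [S1, Section 4.4]. Let $\gamma'$ be the translation-invariant one-particle density matrix of $\Gamma'$. Its kinetic energy is finite because $\mathcal S(\Gamma',\Gamma_0)<\infty$. The function $\mathfrak s(x)=-x\ln x+\varepsilon(1+\varepsilon x)\ln(1+\varepsilon x)$ is concave and vanishes at 0. Jensen's trace inequality and a direct computation give
$$
\operatorname{tr}\mathfrak s(g\gamma'g)\ge\frac\rho{\rho'}\operatorname{tr}\mathfrak s(\gamma'),\qquad
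\operatorname{tr}(-\Delta)g\gamma'g=\frac\rho{\rho'}\operatorname{tr}(-\Delta)\gamma'+\rho'\int|\nabla g|^2 .
$$
Now $\int|\nabla g|^2\le C\ell^{5/2}\le C\alpha^2V$, $\mathcal F(\Gamma'^{\,\rm qf})\ge-CV$, and $0\le1-\rho/\rho'\le C\alpha^2$. Therefore
$$
\mathcal F(\Gamma^g)\le\mathcal F(\Gamma')+C\alpha^2V\le Vf_0+\mathcal S(\Gamma',\Gamma_0)+C\alpha^2V. \tag{6.2}
$$

**Tiling.** For $L\in\ell\mathbb N$, take the product of translates of $\Gamma^g$ over the cubes that tile $\Lambda$. This state satisfies the Dirichlet condition. Its Coulomb energy is
$$
\frac12\iint_{\Lambda^2}\frac{\sigma(x)\sigma(y)}{|x-y|}\,dx\,dy+\frac{L^3}V\,\frac{\vartheta^4}2\iint_{\mathbb T^2}w\,(\rho_2'-\rho'^2), \tag{6.3}
$$
where $\sigma$ is the periodic extension of $\rho'g^2-\rho$.

The function $\sigma$ has mean zero in each cube, and $\|\sigma\|_{L^{6/5}(Q)}^2\le C\|1-g_0^2\|_{L^{6/5}(Q)}^2\le C\ell^{5/2}$. The first term of (6.3) equals
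$$
2\pi\sup_\phi\Big(2\int_\Lambda\sigma\phi-\int|\nabla\phi|^2\Big).
$$
By the Poincaré–Sobolev inequality in each cube, this is at most $C(L^3/V)\ell^{5/2}\le C\alpha^2L^3$.

Multiply (6.1) by $\vartheta^4$. By (5.12), $(1-\vartheta^4)\mathcal S(\Gamma',\Gamma_0)\le C\alpha^2V$. Combining this with (6.2), (6.3) and the variational principle gives
$$
f\le f_0+\alpha e_{\rm x}-\frac{\kappa^3}{12\pi}+C\alpha^2 .
$$
Together with (4.3), this proves Theorem 1. ∎

## 7. Proof of Corollary 3

Write $\kappa^3/(12\pi)=b\,\alpha^{3/2}$, where $b=\frac23\sqrt\pi\,\chi^{3/2}$. The hypotheses give $L^{-3}\mathcal F(\Gamma_L)\to f_0+s$. By the variational principle and Theorem 1, every small $\alpha$ satisfies
$$
\liminf L^{-3}\operatorname{Tr}W\Gamma_L\ge e_{\rm x}-\frac s\alpha-b\,\alpha^{1/2}-C\alpha .
$$
Choose $\alpha=(2s/b)^{2/3}$, or let $\alpha\to0$ if $s=0$. This proves the inequality.

For optimality, take the Gibbs states at coupling $\alpha$. Their density tends to $\rho$ [LN]. Along a subsequence, their relative entropy and their expectation of $W$, both per volume, converge to limits $s_\alpha$ and $e_\alpha$. These satisfy
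$$
f(\alpha)=f_0+s_\alpha+\alpha e_\alpha,\qquad f(2\alpha)\le f_0+s_\alpha+2\alpha e_\alpha .
$$
Hence $s_\alpha\le2f(\alpha)-f(2\alpha)-f_0=O(\alpha^{3/2})$.

Suppose the corollary holds with a coefficient $c'\ge0$ in front of $s^{1/3}$. Then
$$
-b\,\alpha^{3/2}+O(\alpha^2)\ge s_\alpha-c'\alpha s_\alpha^{1/3}\ge-2(c'\alpha/3)^{3/2}.
$$
Letting $\alpha\to0$ gives $c'\ge3(b/2)^{2/3}=\chi(3\pi)^{1/3}$. ∎

## References

[BL] J. Boursier, T. Leblé, *Existence of a fluid phase for the two-dimensional one-component plasma*, arXiv:2611.17174.

[BLPS] N. Benedikter, S. Lill, M. Porta, B. Schlein, *Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit*, arXiv:2610.25262.

[BM] D. Brydges, Ph. Martin, *Coulomb systems at low density*, arXiv:cond-mat/9904122.

[CHN] M. R. Christiansen, C. Hainzl, P. T. Nam, *The correlation energy of the electron gas in the mean-field regime*, arXiv:2405.01386.

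[DMS] A. Deuchert, S. Mayer, R. Seiringer, *The free energy of the two-dimensional dilute Bose gas. I. Lower bound*, arXiv:1910.03372.

[F] J.-R. Fontaine, *Debye–Hückel limit of quantum Coulomb systems. I*, Commun. Math. Phys. 103 (1986), 241–257.

[FL] C. Fefferman, R. de la Llave, *Relativistic stability of matter. I*, Rev. Mat. Iberoamericana 2 (1986).

[G] A. Goldman, *The Palm measure and the Voronoi tessellation for the Ginibre process*, Ann. Appl. Probab. 20 (2010).

[GM] A. Gottlieb, N. Mauser, *Correlation in fermion or boson systems as the minimum of entropy relative to all free states*, arXiv:1403.7640.

[GS] G. M. Graf, J. P. Solovej, *A correlation estimate with applications to quantum systems with Coulomb interactions*, Rev. Math. Phys. 6 (1994).

[I] J. Imbrie, *Debye screening for jellium and other Coulomb systems*, Commun. Math. Phys. 87 (1983).

[J] S. Janson, *Poisson approximation for large deviations*, Random Structures Algorithms 1 (1990).

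[K] T. Kennedy, *Debye–Hückel theory for charge symmetric Coulomb systems*, Commun. Math. Phys. 92 (1983).

[L] R. Lyons, *Determinantal probability: basic properties and conjectures*, arXiv:1406.2707.

[LN] E. H. Lieb, H. Narnhofer, *The thermodynamic limit for jellium*, J. Stat. Phys. 12 (1975).

[LNR] M. Lewin, P. T. Nam, N. Rougerie, *Classical field theory limit of many-body quantum Gibbs states in 2D and 3D*, arXiv:1810.08370.

[MS] O. McBryan, T. Spencer, *On the decay of correlations in SO(n)-symmetric ferromagnets*, Commun. Math. Phys. 53 (1977).

[MW] E. Montroll, J. Ward, *Quantum statistics of interacting particles; general theory and some remarks on properties of an electron gas*, Phys. Fluids 1 (1958).

[OP] M. Ohya, D. Petz, *Quantum Entropy and Its Use*, Springer, 1993.

[S1] R. Seiringer, *A correlation estimate for quantum many-body systems at positive temperature*, Rev. Math. Phys. 18 (2006), 233–253.

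[S2] R. Seiringer, *Free energy of a dilute Bose gas: lower bound*, arXiv:math-ph/0608069.

[ST] T. Shirai, Y. Takahashi, *Random point fields associated with certain Fredholm determinants I*, J. Funct. Anal. 205 (2003).
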